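\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\inv}{inv}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zh}{\hat{\mathbb{Z}}}
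\newcommand{\ve}{\varepsilon}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{The congruence completion of the modular group is a Galois group over $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\SL_2(\Zh)/\{\pm I\}$ is the Galois group of an extension of $\Q$. In particular, $\SL_2(\Z/N\Z)/\{\pm I\}$ is a Galois group over $\Q$ for every $N$; for prime $N$ this is a theorem of Zywina. The problem amounts to realizing all of the groups $\PSL_2(\Z_p)$ with one and the same Brauer obstruction. We do this with two newforms of weight three when $p$ is odd, and by lifting an explicit $S_4$-extension when $p=2$.
\end{abstract}

\maketitle

\section{Introduction and statement of results}\label{sec:intro}

Let $N$ be a positive integer and let $X(N)$ be the complex modular curve of full level $N$. For a commutative ring $R$, we write
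\[
\PSL_2(R):=\SL_2(R)/\{\pm I\}.
\]
(Some authors divide by all scalar matrices; their group is a quotient of ours.) The covering $X(N)\to X(1)$ is Galois with group $\PSL_2(\Z/N\Z)$, and the inverse limit $\PSL_2(\Zh)$ of these groups is the completion of the modular group for the congruence topology. Because of the Weil pairing, specializing this covering realizes its group over $\Q(\zeta_N)$ rather than over $\Q$. One is thus led to the following instance of the inverse Galois problem.

\begin{question}\label{q:main}
Is $\PSL_2(\Z/N\Z)$ a Galois group over $\Q$ for every $N$? Can the realizations be chosen compatibly, so that $\PSL_2(\Zh)$ is a Galois group over $\Q$?
\end{question}

Most of what is known concerns the case in which $N=p$ is prime. By twisting modular curves, Shih \cite{shih} realized $\PSL_2(\F_p)$ whenever $2$, $3$ or $7$ is a non-residue modulo $p$ (see also \cite[Chapter 5]{serretopics}). Malle \cite{malle} treated the primes for which $5$ is a non-residue, and Clark \cite{clark} obtained further primes. Zywina \cite{zywina1} settled the prime case completely, and in \cite{zywina2} he gave a second proof using a newform of weight three that had been considered by Serre \cite[\S 5.5]{serre87}. His representations belong to compatible systems, and from these one can deduce, without much trouble, the case in which $N$ has no small prime factor. At the other extreme, the groups of level $2^a3^b$ are solvable and so are covered by the theorem of Shafarevich. Recent work has pursued the related groups $\PSL_2(\F_{p^2})$ and $\SL_2(\F_p)$ (see \cite{demeio} and \cite{karabiyik}). We have found no treatment of general $N$, or of the profinite group.

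Question \ref{q:main} does not reduce to separate questions at each prime, since $\PSL_2(\Zh)$ is not the product of the groups $\PSL_2(\Z_p)$: the factors of $\SL_2(\Zh)$ share a single sign. To keep track of it, let $G_\Q:=\Gal(\overline{\Q}/\Q)$, let $R$ be a quotient of $\Zh$ in which $-1\neq 1$, and let $r:G_\Q\to\PSL_2(R)$ be a continuous homomorphism. Any continuous map $\tilde r:G_\Q\to\SL_2(R)$ lifting $r$ satisfies
\begin{equation}\label{eq:cocycle}
\tilde r(\sigma)\tilde r(\tau)=c(\sigma,\tau)\,\tilde r(\sigma\tau)
\end{equation}
for a $2$-cocycle $c$ with values in $\{\pm1\}$. We call its class
\[
\ob(r)\in H^2(G_\Q,\{\pm 1\})=\Br(\Q)[2]
\]
the \emph{obstruction} of $r$, and we write $(a,b)$ for the class of the quaternion algebra with parameters $a$ and $b$. The following examples show the role of this invariant.

\begin{example}\label{ex:twoprimes}
Let $p,p'\geq 11$ be distinct primes. The newform of level $32$ used below gives a surjection $G_\Q\to\PSL_2(\F_p)$ with obstruction $(-1,-1)$. The newform of level $27$ in \cite{zywina2} gives a surjection $G_\Q\to\PSL_2(\F_{p'})$, and the computation \eqref{eq:Rcocycle} shows that its obstruction is $(-3,-1)$. Together they realize $\PSL_2(\F_p)\times\PSL_2(\F_{p'})$. Since the two obstructions differ, this realization does not lift to the double cover $\PSL_2(\Z/pp'\Z)$.
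\end{example}

\begin{example}\label{ex:quartic}
The polynomial
\begin{equation}\label{eq:quartic}
P(x):=2x^4+3x^3-x^2-2
\end{equation}
has discriminant $-4\cdot 9421$ and Galois group $S_4\simeq\PSL_2(\Z/4\Z)$. We will see that the resulting surjection $G_\Q\to\PSL_2(\Z/4\Z)$ has obstruction $(-1,-1)$, and that it lifts all the way to $\PSL_2(\Z_2)$.
\end{example}

Our main result answers both parts of Question \ref{q:main}.

\begin{theorem}\label{thm:main}
There is a Galois extension $L/\Q$ with $\Gal(L/\Q)\simeq\PSL_2(\Zh)$. In particular, $\PSL_2(\Z/N\Z)$ is a Galois group over $\Q$ for every positive integer $N$.
\end{theorem}

The obstruction of our extension is $(-1,-1)$, so that over many number fields the sign can be removed.

\begin{corollary}\label{cor:SL2}
Let $L$ be the field constructed in the proof of Theorem \ref{thm:main}, and let $K$ be a number field with $K\cap L=\Q$ in which $-1$ is a sum of two squares. Then $\SL_2(\Zh)$, and hence every $\SL_2(\Z/N\Z)$, is a Galois group over $K$. This applies to $K=\Q(\sqrt{-D})$ for every squarefree $D>0$ with $D\not\equiv 7\pmod 8$ and $D\neq 9421$, and in particular to $\Q(i)$.
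\end{corollary}

Theorem \ref{thm:main} is proved in two steps. The first, an application of Goursat's lemma, reduces it to the following statement.

\begin{theorem}\label{thm:local}
For every prime $p$ there is a continuous surjection $r_p:G_\Q\to\PSL_2(\Z_p)$, unramified outside a finite set of places, with $\ob(r_p)=(-1,-1)$.
\end{theorem}

For odd $p$, we prove Theorem \ref{thm:local} using the idea of Serre and Zywina that a newform of weight three can have projective image in $\PSL_2$. A newform of level $32$ serves for all odd $p\neq7$. For $p\geq 11$, the surjectivity modulo $p$ is Zywina's theorem in another language (see \cite[Theorem 1.3]{zywina1} and the remarks in \cite[\S 1.2]{zywina2}), and we include a short proof. For $p=7$ we use a form of Atkin, Li and Long \cite{all}.

The main work is at $p=2$. The two newforms are of no use there, since their $2$-adic representations are unramified outside $2$, and $\Q$ has no $S_3$-extension with this property. Instead we lift the field of Example \ref{ex:quartic} one power of $2$ at a time, allowing ramification at auxiliary primes. This is the method of Ramakrishna \cite{ramakrishna}, in the Selmer group formulation of Taylor \cite{taylor}. Their arguments are for odd $p$ and proceed by annihilating a dual Selmer group. In our situation no choice of auxiliary primes annihilates it. We show that it can be reduced to order two, and that the reciprocity law forces the surviving class to be orthogonal to the local data at every step.

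In outline, Section \ref{sec:groups} collects the group theory that we need, and Section \ref{sec:gluing} deduces Theorem \ref{thm:main} and Corollary \ref{cor:SL2} from Theorem \ref{thm:local}. Section \ref{sec:prelim} records the results that we quote on newforms and on Galois cohomology. Theorem \ref{thm:local} is proved for odd $p$ in Section \ref{sec:odd} and for $p=2$ in Section \ref{sec:two}. Section \ref{sec:conclusion} mentions two remaining problems.

\subsection{Remarks on computation}
The numerical input consists of four Fourier coefficients, taken from \cite{lmfdb} and \cite{all}, and the facts about $P(x)$ in Lemma \ref{lem:quartic}. The latter can be checked by hand.

\section{Notation and group-theoretic preliminaries}\label{sec:groups}

All homomorphisms and cochains of profinite groups are continuous. We write $v_p$ for the $p$-adic valuation and $G_v$ for a decomposition group of $G_\Q$ at a place $v$. For a field $k$ we put $V(k):=k^\times/(k^\times)^2$, and we denote by $\chi_a$ the $\F_2$-valued character attached to $a\in V(k)$. We also fix the matrices
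\[
u:=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad j:=\begin{pmatrix}1&1\\-2&-1\end{pmatrix}\in\SL_2(\Z).
\]
Note that $j^2=-I$ and $j\equiv u \pmod 2$, and recall that $\SL_2(\Z)$ is generated by $u$ and a conjugate of $u$.

\begin{lemma}\label{lem:product}
A closed subgroup $H\subseteq\SL_2(\Zh)$ that surjects onto $\SL_2(\Z_p)$ for every prime $p$ is equal to $\SL_2(\Zh)$.
\end{lemma}

\begin{proof}
The group $\SL_2(\Z_p)$ is topologically generated by two pro-$p$ subgroups, so its finite abelian quotients are $p$-groups. A non-abelian finite simple quotient kills the pro-$p$ kernel of reduction, and hence is $\PSL_2(\F_p)$. Thus no two of the groups $\SL_2(\Z_p)$ have a finite simple quotient in common.

By Goursat's lemma \cite[Lemma 5.2.1]{ribet}, a closed subgroup of a product $A\times B$ that surjects onto both factors is the fibered product over a common quotient of $A$ and $B$. Since a simple quotient of a finite product is a quotient of one of its factors, induction shows that $H$ surjects onto $\prod_{p\leq x}\SL_2(\Z_p)$ for every $x$.
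\end{proof}

\begin{lemma}\label{lem:orderp}
If $h\in\SL_2(\Z_p)$ satisfies $v_p(\tr h-2)=1$, then $h \bmod p$ has order $p$.
\end{lemma}

\begin{proof}
The reduction of $h$ is unipotent. If it were trivial, then $2-\tr h=\det(h-I)$ would be divisible by $p^2$.
\end{proof}

For $n\geq2$, put $\Gamma_n:=\PSL_2(\Z/2^n\Z)$. It is classical that $\Gamma_2\simeq S_4$, with reduction modulo $2$ giving the map onto $S_3\simeq\SL_2(\F_2)$. Under this isomorphism $u$ is a $4$-cycle and $j$ is a transposition. Let $M$ and $M_4$ be the modules of trace zero $2\times 2$ matrices over $\F_2$ and over $\Z/4\Z$ respectively, with $\Gamma_2$ acting by conjugation. For $n\geq 2$, the map $X\mapsto I+2^nX$ gives isomorphisms
\begin{equation}\label{eq:kernels}
M\simeq\ker(\Gamma_{n+1}\to\Gamma_n),\qquad M_4\simeq\ker(\Gamma_{n+2}\to\Gamma_n).
\end{equation}
The three non-zero nilpotent matrices
\[
e_1:=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad e_2:=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad e_3:=\begin{pmatrix}1&1\\1&1\end{pmatrix}
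\]
form a basis of $M$, which $S_3$ permutes transitively. Both $u$ and $j$ fix $e_1$ and interchange $e_2$ and $e_3$. The matrix $e_2+e_3$ is the reduction of $j$ modulo $2$.

\begin{lemma}\label{lem:generation}
A closed subgroup $H\subseteq\SL_2(\Z_p)$ is equal to $\SL_2(\Z_p)$ in each of the following cases:
\begin{enumerate}
\item $p\geq5$ and $H$ surjects onto $\SL_2(\F_p)$;
\item $p=3$, and $H$ surjects onto $\SL_2(\F_3)$ and contains an element of trace $-2/5$;
\item $p=2$ and $H$ surjects onto $\SL_2(\Z/4\Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is \cite[IV, \S3.4, Lemma 3]{serre68}.

For (2), let $h\in H$ have trace $t=-2/5$. By Lemma \ref{lem:orderp}, $h$ is not scalar modulo $3$. We have $h^3=(t^2-1)h-tI$ and $t^2-1=-21/25$, so $h^3=I+3X$ with $X\not\equiv0\pmod 3$. Then $h^{3^n}\equiv I+3^nX\pmod{3^{n+1}}$ for all $n\geq1$. The trace zero matrices over $\F_3$ form an irreducible $\SL_2(\F_3)$-module, and so by induction $H$ surjects onto every $\SL_2(\Z/3^n\Z)$.

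For (3), choose $h\in H$ with $h\equiv I+2e_1\pmod 4$. Since $e_1^2=0$, we have $h^{2^{n-1}}\equiv I+2^ne_1\pmod{2^{n+1}}$ for all $n\geq 2$. The conjugates of $e_1$ span $M$, and we conclude as before.
\end{proof}

\section{Reducing to one prime at a time}\label{sec:gluing}

In this section we assume Theorem \ref{thm:local} and derive the other results of the introduction.

\begin{proposition}\label{prop:gluing}
For each prime $p$, let $r_p:G_\Q\to\PSL_2(\Z_p)$ be a surjection. The $r_p$ are all induced by one surjection $r:G_\Q\to\PSL_2(\Zh)$ if and only if the classes $\ob(r_p)$ are all equal. In that case $\ob(r)$ is their common value.
\end{proposition}

\begin{proof}
If $r$ exists, then a lift $\tilde r$ as in \eqref{eq:cocycle} projects to lifts of the $r_p$ having the same cocycle. Conversely, let $c$ be a cocycle representing the common class. After multiplying a lift of $r_p$ by a suitable cochain $G_\Q\to\{\pm1\}$, we obtain a lift $\tilde r_p$ whose cocycle is exactly $c$. The map $\tilde r:=(\tilde r_p)_p:G_\Q\to\SL_2(\Zh)$ then satisfies \eqref{eq:cocycle}, and so defines a homomorphism $r:G_\Q\to\PSL_2(\Zh)$. The closed subgroup $\pm\tilde r(G_\Q)$ surjects onto every $\SL_2(\Z_p)$, so $r$ is surjective by Lemma \ref{lem:product}.
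\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:SL2}]
Theorem \ref{thm:local} and Proposition \ref{prop:gluing} give a surjection $r:G_\Q\to\PSL_2(\Zh)$ with $\ob(r)=(-1,-1)$, and we let $L$ be the fixed field of its kernel. This proves Theorem \ref{thm:main}.

If $K$ is as in the corollary, then $r|_{G_K}$ is surjective and $K$ splits $(-1,-1)$. Hence $r|_{G_K}$ lifts to a homomorphism $G_K\to\SL_2(\Zh)$, whose image $H$ satisfies $\pm H=\SL_2(\Zh)$. Since $H$ has index at most two, it contains the square $j^2=-I$, and so $H=\SL_2(\Zh)$.

Finally, $\SL_2(\Zh)$ is topologically generated by two conjugate elements, so $L$ has at most one quadratic subfield. The map $r_2$ constructed in Section \ref{sec:two} shows that this subfield is $\Q(\sqrt{-9421})$. An imaginary quadratic field splits $(-1,-1)$ exactly when $2$ does not split in it, and the last assertion follows.
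\end{proof}

\section{Preliminaries on newforms and Galois cohomology}\label{sec:prelim}

\subsection{Newforms of weight three}\label{ss:newforms}
Let $\chi$ be the Dirichlet character of conductor $4$. Consider a newform of weight $3$ and character $\chi$, whose level $N_0$ is a power of $2$, and let $a_n$ be its Fourier coefficients. Let $p$ be an odd prime. By Deligne \cite{deligne}, there is a representation $\rho:G_\Q\to\GL_2(\mathcal O)$, where $\mathcal O$ is the ring of integers of a finite extension of $\Q_p$, which is unramified at the primes $\ell\nmid 2p$ and satisfies
\[
\det\big(X-\rho(\Frob_\ell)\big)=X^2-a_\ell X+\chi(\ell)\ell^2 .
\]
Let $\bar\rho$ be its semisimplified reduction, taken over $\overline{\F}_p$. Let $\omega$ be the cyclotomic character modulo $p$ and let $\omega_2$ be a fundamental character of level two. We will use three facts.
\begin{enumerate}
\item[(N1)] The prime-to-$p$ Artin conductor of $\bar\rho$ divides $N_0$ (see \cite{carayol89} and \cite{livne}).
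\item[(N2)] Either the restriction of $\bar\rho$ to inertia at $p$ has semisimplification $1\oplus\omega^2$, or it is $\omega_2^2\oplus\omega_2^{2p}$ and $\bar\rho|_{G_p}$ is irreducible (Deligne and Fontaine; see \cite[Theorems 2.5 and 2.6]{edixhoven}).
\item[(N3)] A compact subgroup of $\GL_2(\mathcal O)$ whose traces lie in $\Z_p$ and whose reduction is absolutely irreducible is conjugate to a subgroup of $\GL_2(\Z_p)$ (see \cite[Th\'eor\`eme 2]{carayol94}).
\end{enumerate}

We need two such newforms. The first is the newform $f$ of level $32$ with label 32.3.c.a in \cite{lmfdb}. Its coefficient field is $\Q(i)$ and, up to complex conjugation,
\begin{equation}\label{eq:f}
a_3(f)=4i,\qquad a_5(f)=2,\qquad a_{13}(f)=-14 .
\end{equation}
For the second, it is shown in \cite[\S 8]{all} that
\[
\frac{\eta(16z)^{12}}{\eta(8z)\eta(32z)^5}+2\sqrt{-2}\,\eta(8z)^5\eta(32z)+4\frac{\eta(16z)^{12}}{\eta(8z)^5\eta(32z)}-8\sqrt{-2}\,\eta(8z)\eta(32z)^5
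\]
is a cusp form of weight $3$, character $\chi$ and level dividing $256$, and that it is an eigenform of the Hecke operators at all odd primes. The four eta quotients have integer coefficients, supported on exponents congruent to $1$, $3$, $5$ and $7$ modulo $8$ respectively. We let $g$ be the associated newform, so that
\begin{equation}\label{eq:g}
a_5(g)=4.
\end{equation}
Put $d=1$ for $f$ and $d=2$ for $g$. The relation $\overline{a_\ell}=\chi(\ell)a_\ell$ shows that, for both forms,
\begin{equation}\label{eq:innertwist}
a_\ell\in\Z\ \text{ if } \ell\equiv1 \!\!\pmod 4,\qquad a_\ell\in\sqrt{-d}\,\Z\ \text{ if }\ell\equiv 3\!\!\pmod 4 .
\end{equation}

\subsection{Selmer groups}\label{ss:selmer}
Let $S$ be a finite set of places containing $2$ and $\infty$, and let $G_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $S$. Let $A$ be a finite $G_S$-module of $2$-power order, put $A^*:=\Hom(A,\overline{\Q}^\times)$, and let $\langle\ ,\ \rangle_v$ be the local Tate pairing between $H^1(G_v,A)$ and $H^1(G_v,A^*)$. Given subgroups $L_v\subseteq H^1(G_v,A)$ for $v\in S$, let $\Sel\subseteq H^1(G_S,A)$ consist of the classes that lie locally in every $L_v$. Let $\Sel^*\subseteq H^1(G_S,A^*)$ consist of those that lie locally in every annihilator $L_v^\perp$. The following are standard consequences of Poitou--Tate duality (see \cite[Theorems 8.6.7, 8.6.10 and 8.7.9]{nsw}).
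\begin{enumerate}
\item[(D1)] If $H^1(G_S,A^*)\to\bigoplus_{v\in S}H^1(G_v,A^*)$ is injective, then so is $H^2(G_S,A)\to\bigoplus_{v\in S}H^2(G_v,A)$.
\item[(D2)] Let $z_v\in H^1(G_v,A)$ for $v\in S$. There exists $c\in H^1(G_S,A)$ with $c_v+z_v\in L_v$ for all $v\in S$ if and only if $\sum_{v\in S}\langle z_v,\beta\rangle_v=0$ for all $\beta\in\Sel^*$.
\item[(D3)] (Greenberg--Wiles.) We have
\[
\frac{|\Sel|}{|\Sel^*|}=\frac{|H^0(G_\Q,A)|}{|H^0(G_\Q,A^*)|}\prod_{v\in S}\frac{|L_v|}{|H^0(G_v,A)|}.
\]
\end{enumerate}

\subsection{Lifting modulo powers of two}
Let $G$ be a profinite group and let $\theta:G\to\Gamma_n$ be a homomorphism, where $n\geq2$. By \eqref{eq:kernels}, the obstruction to lifting $\theta$ to $\Gamma_{n+1}$ lies in $H^2(G,M)$. If $\theta'$ is one such lift, then the others are the maps $(I+2^nz)\theta'$ with $z\in Z^1(G,M)$. Let $\delta:H^1(G,M)\to H^2(G,M)$ be the connecting map of
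\begin{equation}\label{eq:M4}
0\longrightarrow M\overset{2}{\longrightarrow}M_4\longrightarrow M\longrightarrow0 .
\end{equation}

\begin{lemma}\label{lem:nextobstruction}
Let $n\geq 2$, let $\varrho:G\to\PSL_2(\Z_2)$ be a homomorphism and let $z\in Z^1(G,M)$. The obstruction to lifting $(I+2^nz)\varrho\bmod 2^{n+1}$ to $\Gamma_{n+2}$ is $\delta[z]$.
\end{lemma}

\begin{proof}
Lift $z$ to a cochain $\tilde z:G\to M_4$ and put $s(\sigma):=(I+2^n\tilde z(\sigma))\varrho(\sigma)\in\Gamma_{n+2}$. By \eqref{eq:kernels},
\[
s(\sigma)s(\tau)s(\sigma\tau)^{-1}=I+2^n\big(\tilde z(\sigma)+\sigma\tilde z(\tau)-\tilde z(\sigma\tau)\big).\qedhere
\]
\end{proof}

\section{Constructing the representations at odd primes}\label{sec:odd}

Let $p$ be an odd prime. We work with the newform $f$ if $p\neq7$ and with $g$ if $p=7$, so that in each case $d$ is the square of a unit in $\Z_p$. Enlarge $\mathcal O$ so that it contains $i$. Write $\chi=(-1)^\ve$ with $\ve:G_\Q\to\{0,1\}$, let $\kappa$ be the $p$-adic cyclotomic character, and put
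\[
R(\sigma):=i^{-\ve(\sigma)}\kappa(\sigma)^{-1}\rho(\sigma).
\]
Since $\det\rho=\chi\kappa^2$, we have $\det R=1$, and
\begin{equation}\label{eq:Rcocycle}
R(\sigma)R(\tau)=(-1)^{\ve(\sigma)\ve(\tau)}R(\sigma\tau).
\end{equation}
The class of this cocycle is $\ve\cup\ve=(-1,-1)$. Moreover $H:=\pm R(G_\Q)$ is a compact subgroup of $\SL_2(\mathcal O)$, and its traces lie in $\Z_p$ by \eqref{eq:innertwist} and the Chebotarev density theorem. To prove Theorem \ref{thm:local} for $p$, it therefore suffices to show that $H$ is conjugate to $\SL_2(\Z_p)$.

\begin{lemma}\label{lem:irreducible}
The representation $\bar\rho$ is irreducible.
\end{lemma}

\begin{proof}
If not, then (N2) gives $\bar\rho\simeq\psi_1\oplus\psi_2\omega^2$, where $\psi_1$ and $\psi_2$ have $2$-power conductor and $\psi_1\psi_2=\chi$.

Suppose that $p\neq 7$. If one of the $\psi_i$ had conductor divisible by $8$, then so would the other, contradicting (N1). Hence $a_\ell(f)\equiv1+\ell^2\pmod p$ for all primes $\ell\equiv1\pmod 4$ other than $p$. By \eqref{eq:f}, taking $\ell=5$ shows that $p=5$ or $p\mid 24$, so that $p\in\{3,5\}$. Taking $\ell=13$ then gives $p\mid184$, which is false.

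Suppose that $p=7$. By \eqref{eq:g}, $\psi_1(5)$ is a root of $X^2-4X+25\equiv(X-2)^2\pmod 7$, and so it has order $3$. But a character of $2$-power conductor has $2$-power order.
\end{proof}

By (N3), we may now assume that $H\subseteq\SL_2(\Z_p)$. Its reduction $\overline H$ is absolutely irreducible. By \cite[Proposition 15]{serre72}, it follows that $\overline H=\SL_2(\F_p)$ as soon as $p$ divides $|\overline H|$.

\subsection{The primes $p\in\{3,5,7\}$}
Recall that $-I\in H$. By \eqref{eq:f} and \eqref{eq:g}, one of the elements $\pm R(\Frob_\ell)\in H$ has the trace $t$ shown below.
\[
\begin{array}{|c||c|c|c|c|}
\hline
p&\text{newform}&\ell&t&t-2\\
\hline
3&f&5&-2/5&-12/5\\
5&f&3&-4/3&-10/3\\
7&g&5&-4/5&-14/5\\
\hline
\end{array}
\]
In each case $v_p(t-2)=1$, so $p$ divides $|\overline H|$ by Lemma \ref{lem:orderp}. Lemma \ref{lem:generation} now gives $H=\SL_2(\Z_p)$.

\subsection{The primes $p\geq11$}
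Suppose that $p\nmid|\overline H|$. By \cite[Proposition 16]{serre72}, the image of $\overline H$ in $\PSL_2(\F_p)$ is dihedral or is isomorphic to $A_4$, $S_4$ or $A_5$. By (N2), the inertia group at $p$ maps onto a cyclic subgroup of this image, of order $(p\pm1)/2\geq5$.

In the dihedral case, this subgroup lies in the cyclic subgroup of index two. The corresponding quadratic character is then unramified outside $2$, and so it is non-trivial at $\Frob_3$ or at $\Frob_5$. Elements outside the cyclic subgroup have trace zero, whereas $a_3(f)$ and $a_5(f)$ are units at $p$. This is a contradiction.

In the remaining cases every element of the image has order at most $5$, which forces $p=11$. The trace $t$ of any element of $\overline H$ then satisfies $t^2\in\{0,1,2,4\}$ or $t^4-3t^2+1=0$. But $R(\Frob_3)$ has $t^2=16/9\equiv3\pmod{11}$, which satisfies neither condition.

Thus $p$ divides $|\overline H|$, and $H=\SL_2(\Z_p)$ by Lemma \ref{lem:generation}. This completes the proof of Theorem \ref{thm:local} for odd $p$.

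\section{Constructing the representation at the prime two}\label{sec:two}

Throughout this section we put
\[
m:=9421,\qquad \Delta:=-m,\qquad S_0:=\{\infty,2,m\},\qquad k_v:=\Q_v(\sqrt\Delta).
\]
The number $m$ is prime and $m\equiv5\pmod 8$. In particular, the classes of $-1$, $2$ and $m$ form a basis of $V(\Q_2)$.

\subsection{The level $4$}
Let $E$ be the splitting field of the polynomial $P$ in \eqref{eq:quartic}.

\begin{lemma}\label{lem:quartic}
We have $\Gal(E/\Q)\simeq S_4$. The field $E$ is unramified outside $S_0$, and its only quadratic subfield is $\Q(\sqrt\Delta)$. At each $v\in S_0$, the decomposition group is generated by a transposition and the completion of $E$ is $k_v$.
\end{lemma}

\begin{proof}
The classical invariants of the quartic $P$ are $-47$ and $776$, so its discriminant is
\[
\big(4(-47)^3-776^2\big)/27=4\Delta.
\]
Modulo $3$, $P$ is a multiple of the irreducible polynomial $x^4+x^2+2$, and modulo $5$ it has exactly one root. The Galois group therefore contains a $4$-cycle and a $3$-cycle, and so is $S_4$.

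Since $\Delta$ is not a square in $\Q_v$ for $v\in S_0$, it remains to see that $P$ has two roots in each of these fields. For $v=\infty$ this holds because the discriminant is negative. For $v=2$, the Newton polygon has two segments of length one. For $v=m$ we have
\[
P(x)\equiv(x-1669)^2(2x^2+6679x+1104)\pmod m .
\]
The quadratic factor does not vanish at $1669$, and its discriminant is congruent to $1195=5\cdot239$. This is a square modulo $m$ by quadratic reciprocity, because $m\equiv1\pmod{20}$ and $m\equiv10^2\pmod{239}$. Hensel's lemma now gives the two roots.
\end{proof}

Let $\theta_2:G_\Q\to\Gamma_2\simeq S_4$ be the resulting surjection. We let $G_\Q$ act on $M$ and $M_4$ through $\theta_2$.

\begin{lemma}\label{lem:ob}
We have $\ob(\theta_2)=(-1,-1)$.
\end{lemma}

\begin{proof}
At $v\notin S_0$, both $\ob(\theta_2)$ and $(\Delta,-1)$ are locally trivial. At $v\in S_0$, the preimage of $\theta_2(G_v)$ in $\SL_2(\Z/4\Z)$ is conjugate to the cyclic group $\langle j\rangle$ of order $4$. The local obstruction is therefore $\chi_\Delta\cup\chi_\Delta=(\Delta,-1)$. Hence $\ob(\theta_2)=(\Delta,-1)$, which equals $(-1,-1)$ because $m$ is a sum of two squares.
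\end{proof}

Any lift of $\theta_2$ to $\PSL_2(\Z_2)$ has the same obstruction as $\theta_2$, and it is surjective by Lemma \ref{lem:generation}(3), applied to the preimage of its image in $\SL_2(\Z_2)$. Thus Theorem \ref{thm:local} for $p=2$ follows from the next proposition, whose proof occupies the rest of this section.

\begin{proposition}\label{prop:lift}
There is a finite set $S\supseteq S_0$ for which $\theta_2$ lifts to a homomorphism $G_S\to\PSL_2(\Z_2)$.
\end{proposition}

\subsection{The local conditions}

\begin{definition}
A prime $q$ is \emph{auxiliary} if $q\equiv1\pmod 8$ and $\theta_2(\Frob_q)$ is a $4$-cycle.
\end{definition}

We choose the decomposition groups so that $\theta_2(G_v)=\langle j\rangle$ for $v\in S_0$, and so that $\theta_2(\Frob_q)=u$ for auxiliary $q$. At each of these places $k_v$ is a quadratic extension of $\Q_v$, and we write $\ve_v:G_v\to\{0,1\}$ for its character. An element $\sigma\in G_v$ fixes $e_1$, and it interchanges $e_2$ and $e_3$ exactly when $\ve_v(\sigma)=1$. In particular $|H^0(G_v,M)|=4$.

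Let $F\subseteq E$ be the cubic field fixed by the stabilizer of $e_1$. Then $M$ is induced from the trivial module $\F_2$ of $G_F$. We identify $M^*$ with $M$ by declaring the basis $e_1,e_2,e_3$ to be orthonormal. Shapiro's lemma and Kummer theory give
\[
H^1(G_\Q,M)=V(F),\qquad H^1(G_v,M)=V(\Q_v)\times V(k_v)\quad(v\in S_0\text{ or }v\text{ auxiliary}),
\]
and the local pairing is the sum of the Hilbert symbols of the two factors. For $a\in V(\Q_v)$, the cocycles $\chi_ae_1$ and $\chi_a(e_2+e_3)$ have classes $(a,1)$ and $(1,a)$ respectively. The norm $\Nm:V(F)\to V(\Q)$ is given locally by $(a,b)\mapsto a\Nm_{k_v/\Q_v}(b)$.

For $v\in S_0$, let $U_v\subseteq V(\Q_v)$ be the group of classes whose character lifts to a homomorphism $G_v\to\Z_2$. By local class field theory,
\[
U_\infty=\{1\},\qquad U_m=\langle2\rangle,\qquad U_2=\langle2,5\rangle .
\]
None of these groups contains $\Delta$, so each of them injects into $V(k_v)$. We define
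\begin{equation}\label{eq:Lv}
L_v:=\langle\Delta\rangle\times U_v\quad(v\in S_0),\qquad\qquad L_q:=V(\Q_q)\times\{1\}\quad(q\text{ auxiliary}).
\end{equation}
Thus
\begin{equation}\label{eq:sizes}
|L_\infty|=2,\qquad|L_m|=4,\qquad|L_2|=8,\qquad|L_q|=4,
\end{equation}
and $L_q^\perp=\{1\}\times V(k_q)$.

\begin{lemma}\label{lem:local}
Let $v$ be in $S_0$ or auxiliary. There is a non-empty set $\mathcal C_v$ of lifts $G_v\to\PSL_2(\Z_2)$ of $\theta_2|_{G_v}$ with the following property. If $n\geq2$, if $\varrho\in\mathcal C_v$ and if $z$ is a cocycle whose class lies in $L_v$, then $(I+2^nz)\varrho$ is congruent modulo $2^{n+1}$ to an element of $\mathcal C_v$.
\end{lemma}

\begin{proof}
Suppose first that $v\in S_0$. Let $\mathcal C_v$ consist of the maps
\[
\varrho(\sigma)=\pm J^{\ve_v(\sigma)}\exp\big(4w(\sigma)J\big),
\]
where $w\in\Hom(G_v,\Z_2)$, and where $J\in\SL_2(\Z_2)$ has trace zero and satisfies $J\equiv j\pmod4$. Since $J^2=-I$, these maps are homomorphisms, and they lift $\theta_2|_{G_v}$. The only non-zero coboundary is $\ve_v(e_2+e_3)$. Hence the cocycles with class in $L_v$ are the sums
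\[
\ve_vX+w'(e_2+e_3),\qquad X\in\langle e_1,\,e_2+e_3\rangle,\quad w'\in\Hom(G_v,\Z_2),
\]
and we may treat the two summands separately.

Replacing $w$ by $w+2^{n-2}w'$ multiplies $\varrho$ by $\exp(2^nw'J)$, which is congruent to $I+2^nw'(e_2+e_3)$ modulo $2^{n+1}$. This handles the second summand.

For the first, note that $\tr(XJ)\equiv0\pmod 2$ for both $X=e_1$ and $X=e_2+e_3$. Modulo $2^{n+1}$, the matrix $(I+2^nX)J$ therefore has the form $\mat{a}{b}{c}{-a}$, with determinant $1$ and with $b$ odd. Lifting $a$ and $b$ to $\Z_2$ and putting $c=-(1+a^2)/b$, we obtain a matrix $J'\in\SL_2(\Z_2)$ of trace zero with $J'\equiv(I+2^nX)J\pmod{2^{n+1}}$. Since
\[
\exp(4wJ)=\cos(4w)I+\sin(4w)J,\qquad \sin(4w)\in4\Z_2,
\]
replacing $J$ by $J'$ does not change the exponential factor modulo $2^{n+1}$. It thus multiplies $\varrho$ by $I+2^n\ve_vX$, as required.

Now let $v=q$ be auxiliary, and choose $\lambda\in1+4\Z_2$ with $\lambda^2=q$. The maximal pro-$2$ quotient of $G_q$ is generated by a Frobenius element $\phi$ and a generator $\tau$ of inertia, subject to the single relation $\phi\tau\phi^{-1}=\tau^q$. Let $\mathcal C_q$ consist of the homomorphisms given by
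\[
\phi\mapsto\pm h\begin{pmatrix}\lambda&b\\0&\lambda^{-1}\end{pmatrix}h^{-1},\qquad\tau\mapsto\pm h\begin{pmatrix}1&x\\0&1\end{pmatrix}h^{-1},
\]
where $b\in1+4\Z_2$, $x\in4\Z_2$, and $h\in\SL_2(\Z_2)$ satisfies $h\equiv I\pmod 4$. These matrices generate a pro-$2$ group, they satisfy the relation, and they reduce to $u$ and $I$ modulo $4$. Changing $b$ and $x$ by multiples of $2^n$ accounts for the cocycles in $\Hom(G_q,\F_2)e_1$. Multiplying $h$ by an element congruent to $I+2^nY$ modulo $2^{n+1}$ accounts for the coboundary of $Y\in M$. Together these generate all cocycles with class in $L_q$.
\end{proof}

\subsection{Choosing the auxiliary primes}
For a finite set $Q$ of auxiliary primes, let $\Sel(Q)$ and $\Sel^*(Q)$ be the groups of Section \ref{ss:selmer} for the module $M$, the set $S=S_0\cup Q$ and the conditions \eqref{eq:Lv}. We regard both as subgroups of $V(F)$. By (D3) and \eqref{eq:sizes},
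\begin{equation}\label{eq:balanced}
|\Sel(Q)|=|\Sel^*(Q)| .
\end{equation}
Since $[F:\Q]$ is odd, we may regard $V(\Q)$ as a subgroup of $V(F)$, on which $\Nm$ is the identity. The class $\Delta$ is locally $(\Delta,1)$ at each $v\in S$, and so it belongs to $\Sel(Q)$ for every $Q$. We now show that all other classes can be removed.

\begin{lemma}\label{lem:partner}
Let $\alpha\in\Sel(Q)$ with $\alpha\notin\{1,\Delta\}$, and put $\alpha':=\alpha\Nm(\alpha)$. Then $\alpha'\in\Sel^*(Q)$ and $\alpha'\notin V(\Q)$. Moreover, the first component of $\alpha'$ at $m$ is trivial.
\end{lemma}

\begin{proof}
Like $\alpha$, the class $\alpha'$ is unramified outside $S$. At $v\in S_0$ we have $\alpha=(a,b)$ with $a\in\langle\Delta\rangle$ and $b\in U_v$. Hence $\Nm(\alpha)=a$ and $\alpha'=(1,b)$. The Hilbert symbol of $k_v$ vanishes on pairs of elements of $\Q_v^\times$, because $k_v$ splits every quaternion algebra over $\Q_v$. Thus $\alpha'\in L_v^\perp$. At $q\in Q$ we have $\alpha=(a,1)$, and so $\alpha'=(1,a)\in L_q^\perp$. This proves the first and last assertions.

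Suppose that $\alpha'\in V(\Q)$. Since $\Nm(\alpha')=1$, we have $\alpha'=1$, and so $\alpha\in V(\Q)$. At each $q\in Q$, the class $\alpha$ becomes a square in the unramified extension $k_q$, so it has even valuation. Therefore $\alpha\in\langle-1,2,m\rangle$. This group injects into $V(\Q_2)$, and the condition at $2$ gives $\alpha\in\{1,\Delta\}$, contrary to assumption.
\end{proof}

\begin{lemma}\label{lem:chebotarev}
With $\alpha$ and $\alpha'$ as in Lemma \ref{lem:partner}, there is an auxiliary prime $q\notin Q$ at which $\alpha\notin L_q$ and $\alpha'\notin L_q^\perp$.
\end{lemma}

\begin{proof}
The group $\theta_2(G_F)$ has order $8$ and contains $\langle u\rangle$ with index two. Let $\gamma\in V(F)$ be the class corresponding to this subgroup. An element $\sigma\in G_F$ with $\chi_\gamma(\sigma)=0$ and $\chi_\Delta(\sigma)=1$ then maps to one of the $4$-cycles $u^{\pm1}$. Put $W:=\langle\gamma,-1,2\rangle\subseteq V(F)$. We claim that $W$ contains neither $\Delta$ nor $\alpha'$.

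Clearly $\Delta\notin\langle-1,2\rangle$. If $\Delta\in\gamma\langle-1,2\rangle$, then $\gamma\in V(\Q)$. As $E$ has only one quadratic subfield, this gives $\gamma=\Delta$, which is false because $\chi_\gamma$ and $\chi_\Delta$ differ on $u$.

Next, $\alpha'\notin\langle-1,2\rangle$ by Lemma \ref{lem:partner}. Since $\theta_2(G_m)=\langle j\rangle$ and $j\notin\langle u\rangle$, the first component of $\gamma$ at $m$ is $\Delta$. Hence the first component at $m$ of any element of $\gamma\langle-1,2\rangle$ has odd valuation, whereas that of $\alpha'$ is trivial. The claim follows.

Two non-zero vectors of an $\F_2$-vector space always admit a linear functional taking the value $1$ on both. Applying this in $V(F)/W$ and using Kummer theory, we find $\sigma\in G_F$ with
\[
\chi_\gamma(\sigma)=\chi_{-1}(\sigma)=\chi_2(\sigma)=0,\qquad\chi_\Delta(\sigma)=\chi_{\alpha'}(\sigma)=1 .
\]
Choose a prime $q\notin S$ whose Frobenius class in the Galois closure of $E(\zeta_8,\sqrt{\alpha'})$ over $\Q$ contains $\sigma$. Then $q$ is auxiliary, and $\alpha'$ is not a square at the unique prime of $F$ of degree one above $q$. In other words, the first component of $\alpha'$ at $q$ is non-trivial, so that $\alpha'\notin L_q^\perp$. If $\alpha=(a,b)$ at $q$, then this component is $\Nm_{k_q/\Q_q}(b)$. Hence $b\neq1$, and $\alpha\notin L_q$.
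\end{proof}

\begin{proposition}\label{prop:selmer}
There is a finite set $Q$ of auxiliary primes with $|\Sel(Q)|=|\Sel^*(Q)|=2$.
\end{proposition}

\begin{proof}
The group $\Sel(\emptyset)$ is finite. By \eqref{eq:balanced}, it is therefore enough to show that, for $\alpha$ and $q$ as in Lemma \ref{lem:chebotarev}, we have $\Sel(Q\cup\{q\})\subsetneq\Sel(Q)$.

Let $L_q^{\mathrm{ur}}\subseteq H^1(G_q,M)$ be the unramified subgroup, which has order $4$ and is its own annihilator. Let $\Sigma$ and $\Sigma^*$ be the Selmer and dual Selmer groups defined by the given conditions on $S_0\cup Q$ and the condition $L_q+L_q^{\mathrm{ur}}$ at $q$. The latter has order $8$, and its annihilator $L_q^\perp\cap L_q^{\mathrm{ur}}$ has index two in $L_q^{\mathrm{ur}}$. Since $\alpha'\in\Sel^*(Q)$ does not lie in $L_q^\perp$, the group $\Sigma^*$ has index exactly two in $\Sel^*(Q)$. By (D3) and \eqref{eq:balanced},
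\[
|\Sigma|=2|\Sigma^*|=|\Sel^*(Q)|=|\Sel(Q)| .
\]
As $\Sel(Q)\subseteq\Sigma$, these two groups are equal. Hence $\Sel(Q\cup\{q\})\subseteq\Sel(Q)$, and the inclusion is strict because $\alpha\notin L_q$.
\end{proof}

\subsection{The surviving dual class}
Fix $Q$ as in Proposition \ref{prop:selmer} and put $S:=S_0\cup Q$. Let $t:M\to\F_2\simeq\mu_2$ be the sum of the coordinates with respect to $e_1,e_2,e_3$, so that $t\in H^0(G_S,M^*)$. The dual of \eqref{eq:M4} is an exact sequence $0\to M^*\to M_4^*\to M^*\to0$. We define $\beta\in H^1(G_S,M^*)$ to be the image of $t$ under its connecting map. The compatibility of cup products with connecting maps gives
\begin{equation}\label{eq:adjoint}
\langle z,\beta\rangle_v=\inv_v\big(t(\delta z)\big)\qquad\big(v\in S,\ z\in H^1(G_v,M)\big),
\end{equation}
where $t(\delta z)\in H^2(G_v,\mu_2)=\Br(\Q_v)[2]$.

\begin{lemma}\label{lem:beta}
The class $\beta$ is non-trivial on the decomposition group at $2$, and it generates $\Sel^*(Q)$.
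\end{lemma}

\begin{proof}
Suppose that $\beta$ is trivial at $2$. Then $t$, viewed as a map on $2M_4$, extends to a homomorphism $M_4\to\mu_4$ that is equivariant for the decomposition group. This extension is surjective because $t\neq0$. The absolute Galois group of $k_2$ acts trivially on $M_4$, and hence on $\mu_4$. Thus $k_2=\Q_2(i)$, and $m$ is a square in $\Q_2$, which is false.

Now let $v\in S$, let $z$ be a cocycle with class in $L_v$ and let $\varrho\in\mathcal C_v$. By Lemma \ref{lem:local}, the homomorphism $(I+4z)\varrho\bmod 8$ lifts to $\Gamma_4$. Lemma \ref{lem:nextobstruction} gives $\delta[z]=0$, and so $\langle z,\beta\rangle_v=0$ by \eqref{eq:adjoint}. Therefore $\beta$ is a non-trivial element of the group $\Sel^*(Q)$, which has order two.
\end{proof}

A class in $H^1(G_S,M^*)$ that is locally trivial on $S$ lies in $\Sel^*(Q)$, and so it is trivial by Lemma \ref{lem:beta}. By (D1), we conclude that
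\begin{equation}\label{eq:sha}
H^2(G_S,M)\longrightarrow\bigoplus_{v\in S}H^2(G_v,M)\quad\text{is injective.}
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:lift}]
We construct compatible homomorphisms $\theta_n:G_S\to\Gamma_n$ for $n\geq2$ such that, for each $v\in S$, the restriction $\theta_n|_{G_v}$ is the reduction of an element of $\mathcal C_v$. Their inverse limit is the required lift. The given map $\theta_2$ has this property, since each $\mathcal C_v$ is non-empty.

Suppose that $\theta_n$ has been constructed, and choose $\varrho_v\in\mathcal C_v$ reducing to $\theta_n|_{G_v}$. The obstruction to lifting $\theta_n$ is locally trivial on $S$, so by \eqref{eq:sha} there is a lift $\theta':G_S\to\Gamma_{n+1}$. For each $v\in S$ we may write
\[
\theta'|_{G_v}\equiv(I+2^nz_v)\varrho_v\pmod{2^{n+1}},\qquad z_v\in Z^1(G_v,M).
\]
Let $o\in H^2(G_S,M)$ be the obstruction to lifting $\theta'$ one step further, to $\Gamma_{n+2}$. By Lemma \ref{lem:nextobstruction}, its restriction to $G_v$ is $\delta[z_v]$. The class $t(o)\in H^2(G_S,\mu_2)$ defines an element of $\Br(\Q)$ that is split outside $S$. Hence \eqref{eq:adjoint} and the reciprocity law give
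\[
\sum_{v\in S}\langle z_v,\beta\rangle_v=\sum_{v\in S}\inv_v\big(t(o)\big)=0 .
\]
Since $\beta$ generates $\Sel^*(Q)$, it follows from (D2) that there is a cocycle $c\in Z^1(G_S,M)$ such that the class of $c|_{G_v}+z_v$ lies in $L_v$ for every $v\in S$. Put $\theta_{n+1}:=(I+2^nc)\theta'$. This is a lift of $\theta_n$, and
\[
\theta_{n+1}|_{G_v}\equiv\big(I+2^n(c|_{G_v}+z_v)\big)\varrho_v\pmod{2^{n+1}} .
\]
By Lemma \ref{lem:local}, the right-hand side is the reduction of an element of $\mathcal C_v$. This completes the induction, and with it the proofs of Theorem \ref{thm:local}, Theorem \ref{thm:main} and Corollary \ref{cor:SL2}.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

The obstruction $(-1,-1)$ is non-trivial at the real place, so our extension says nothing about $\SL_2(\F_p)$ over $\Q$. For $p\geq 5$, a realization of that group requires a totally real $\PSL_2(\F_p)$-extension with trivial obstruction; see \cite{karabiyik} for recent progress. Moreover, for each odd $p$ our construction uses a single newform, and therefore produces a single field. We do not know whether $\PSL_2(\Z/N\Z)$ is realized by infinitely many linearly disjoint extensions of $\Q$ for every $N$, as would follow from a regular realization over $\Q(T)$.

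\end{document}
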